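\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\n}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
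\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Vanishing of simplicial volume]{Vanishing of simplicial volume for closed nonpositively curved four-manifolds with zero Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed nonpositively curved $4$-manifold with zero Euler characteristic has zero simplicial volume. This was known for real analytic metrics. It is the converse of a theorem of Kim and Wan, and the two results together give the conjecture of Connell, Ruan and Wang that these invariants vanish simultaneously. The proof determines the geometry of such a manifold: its Ricci tensor is degenerate at every point, and it can be cut along flat hypersurfaces into pieces that are finitely covered by products with a circle.
\end{abstract}

\maketitle

\section{Introduction}

The simplicial volume $\|M\|$ of a closed connected oriented manifold is the infimum of $\sum|a_i|$ over the real singular cycles $\sum a_i\sigma_i$ in its fundamental class \cite{Gro82}. It is multiplicative under finite covers, which also defines it for nonorientable manifolds.

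In nonpositive curvature, one would like to know exactly when this invariant is positive. Positivity holds in negative curvature \cite{Gro82}, for locally symmetric spaces of noncompact type \cite{LS06,BK07}, and whenever the sectional curvature is negative at one point \cite[Corollary 1.6]{CW20}. Gromov asked whether $\chi(M)\ne0$ forces $\|M\|>0$ for every closed aspherical manifold \cite[p.~232]{Gro93}. The reverse implication fails for a product of two hyperbolic $3$-manifolds. In dimension four, however, Connell, Ruan and Wang expect both implications to hold \cite[Conjecture 4]{CRW}.

\begin{con}\label{con}
For a closed nonpositively curved $4$-manifold $M$, the conditions $\|M\|=0$ and $\chi(M)=0$ are equivalent.
\end{con}

One implication is contained in the main theorem of Kim and Wan \cite[Theorem 1.4]{KW}, which states that every such manifold satisfies
\begin{equation}\label{KW}
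\|M\|\ge \tfrac1{11}|\chi(M)|.
\end{equation}
Bucher, Francaviglia and Rago \cite{BFR} prove an inequality of this type in all dimensions for manifolds with an immersed straightening.

The other implication has been known only for real analytic metrics. Connell, Ruan and Wang \cite[Theorem 1]{CRW} showed that if $\chi(M)=0$, then the Ricci tensor degenerates at some point, and the set where it is nondegenerate is foliated by flat totally geodesic hypersurfaces. In the analytic case they deduced, using work of Schroeder \cite{Sch}, that the universal cover has a Euclidean factor. For smooth metrics that conclusion is false, as the generalized graph manifolds show.

In this paper we remove the analyticity assumption, and we describe all smooth nonpositively curved metrics on closed $4$-manifolds with $\chi=0$ up to a decomposition into locally split pieces.

\begin{thm}\label{main}
Let $M$ be a closed connected $4$-manifold with a smooth metric of nonpositive sectional curvature. The following are equivalent.
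\begin{itemize}
\item[(i)] $\chi(M)=0$.
\item[(ii)] The Ricci tensor is degenerate at every point.
\item[(iii)] $M$ can be cut along finitely many (possibly no) disjoint closed flat totally geodesic hypersurfaces so that each piece has a finite cover diffeomorphic to $S^1\times Y^3$, in which the circles are the orbits of a parallel vector field.
\end{itemize}
If these conditions hold, then $\|M\|=0$.
\end{thm}

The Gauss--Bonnet integrand is nonnegative in this setting, so $\chi(M)\geq0$. Theorem \ref{main} therefore turns the positivity criterion \eqref{KW} into an exact dichotomy, decided by the Ricci tensor at a single point.

\begin{cor}\label{cor1}
Conjecture \ref{con} holds. More precisely, for a closed nonpositively curved $4$-manifold $M$ exactly one of the following occurs:
\begin{itemize}
\item[(a)] $\Ric$ is degenerate everywhere, and $\|M\|=\chi(M)=0$;
\item[(b)] $\Ric$ is negative definite at some point, and $\|M\|\ge\chi(M)/11\ge 1/11$.
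\end{itemize}
\end{cor}

In \cite{KW}, positivity is deduced from a Ricci condition only when $\Ric$ is negative definite everywhere. Since a closed flat totally geodesic hypersurface contributes a subgroup $\Z^3$ to $\pi_1(M)$, Theorem \ref{main} also gives the following.

\begin{cor}
Let $M$ be a closed nonpositively curved $4$-manifold whose fundamental group contains no $\Z^3$. Then $\chi(M)>0$ unless $M$ is finitely covered by a product $S^1\times Y^3$.
\end{cor}

\begin{rem}
We do not improve the constant in \eqref{KW}, and we say nothing about Gromov's question in higher dimensions. The inequality \eqref{KW} is quoted from \cite{KW} and is used only for the lower bound in Corollary \ref{cor1}(b); Theorem \ref{main} is independent of it. We keep the two apart because the proof in \cite{KW} takes a limit of Gauss--Bonnet integrals over embedded approximations of geodesic simplices, and we have not been able to verify that step at points where a simplex is not immersed (see \cite{BFR} for the failure of immersion).
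\end{rem}

The main difficulty in Theorem \ref{main} is that the sets on which the curvature has a given rank may be very irregular. We start from the pointwise analysis of \cite{CRW}, and use a new divergence identity to show that $\Ric$ is degenerate everywhere. The metric then splits locally; this step follows Florit and Ziller \cite{FZ} (see also Brooks \cite{Bro}). Next, a unique continuation argument shows that the boundary of a maximal split region is flat in the tangential directions. Finally, we prove that enough of these regions close up, and compare them with the characteristic splitting of Leeb and Scott \cite{LeSc}.

\section{Vanishing of simplicial volume}

We first collect the facts that we need on nullity and parallel sets. We then study the curvature tensor, the boundaries of parallel sets and the pieces of the characteristic splitting, and finally prove the main theorem. Throughout, $M$ is as in Theorem \ref{main} and $X$ is its universal cover. Except in Section \ref{sec-proof}, \emph{we assume that $\chi(M)=0$}.

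\subsection{Nullity and parallel sets}

\subsubsection{The curvature tensor}
Let $R(x,y)=[\n_x,\n_y]-\n_{[x,y]}$. Let $\cR$ be the curvature operator, with the sign for which $\la\cR(x\wedge y),x\wedge y\ra=-K(x,y)$ when $x,y$ are orthonormal. A vector $v$ is \emph{null} if $R(v,\cdot)=0$, and $\cN$ denotes the space of null vectors. A plane of zero curvature maximizes $K$, so $K(x,y)=0$ implies $R(x,y)y=0$. By polarization and the first Bianchi identity, it follows that $\cN=\ker\Ric$.

The next lemma is essentially contained in \cite[Section 2]{CRW}.

\begin{lem}\label{alg}
At each point, $\im\cR$ is contained in $\Lambda^2u^\perp$ for some unit vector $u$, or in $\nu\wedge\nu^\perp$ for some unit vector $\nu$.
\end{lem}

\begin{proof}
In a suitable orthonormal basis, the Gauss--Bonnet integrand is a positive multiple of
\[
K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}+R_{1234}^2+R_{1342}^2+R_{1423}^2;
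\]
see \cite[p.~125]{Che}. All six terms are nonnegative, so all vanish. Choose a plane of zero curvature from each of the three pairs. Either these planes share a basis vector $u$, which is then null, or they are the coordinate planes of a hyperplane $\nu^\perp$. In the second case $R(e_i,e_j)$ kills $e_i$ and $e_j$ for each of these planes, and $R_{ijkl}=0$ for distinct indices. Hence $\cR$ vanishes on $\Lambda^2\nu^\perp$.
\end{proof}

All bivectors in these two spaces are decomposable, so $\cR\ge0$. By the \emph{rank} of a point we mean the rank of $\cR$. At a point of rank one, $\cN$ is a plane. The points of rank at least two form the open set $W=\{\tau>0\}$, where $\tau$ is the second elementary symmetric function of the eigenvalues of $\cR$. It is the disjoint union of three sets:
\begin{itemize}
\item $W_2$, where $\im\cR=\nu\wedge E$ for a plane $E\subset\nu^\perp$, and $\cN=(\R\nu\oplus E)^\perp$;
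\item $W_A$, where $\im\cR=\Lambda^2u^\perp$ and $\cN=\R u$;
\item $W_B$, where $\im\cR=\nu\wedge\nu^\perp$ and $\cN=0$.
\end{itemize}
The sets $W_A$ and $W_B$ are open. We use the same letters for their preimages in $X$.

The Einstein tensor $\cG=\Ric-\frac12\mathrm{Scal}\,g$ is divergence free. For a unit vector $n$, the number $-\cG(n,n)$ is the sum of the three sectional curvatures of an orthonormal basis of $n^\perp$. Thus $\cG\ge0$. Its kernel is $0$ on $W_A$, is $\R\nu$ on $W_2$, and is $\cN^\perp$ at points of rank one.

\subsubsection{Null geodesics}
On an open set where $\dim\cN$ is constant, $\cN$ is tangent to a foliation with flat totally geodesic leaves \cite{Mal}. For a section $v$ of $\cN$, the splitting tensor $C_v\in\mathrm{End}(\cN^\perp)$ sends $x$ to the $\cN^\perp$-component of $\n_xv$. It depends linearly on the value of $v$. Along a geodesic we always identify tangent spaces by parallel transport.

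Suppose that $\n_vv=0$, and let $J$ commute with $v$. Then $J$ is a Jacobi field along each flow line, so $J(s)=(1+s\n v)J(0)$ and $(\n v)(s)=\n v\,(1+s\n v)^{-1}$. Since $R(v,J)=0$, every tensor field $\Theta$ satisfies
\begin{equation}\label{transport}
\n_v\Theta=0\quad\Longrightarrow\quad\n_v(\n_J\Theta)=0 .
\end{equation}

\begin{lem}\label{null}
Let $\sigma\colon[0,b]\to X$ be a geodesic with $\sigma([0,b))$ in a leaf of $\cN$, and let $C=C_{\dot\sigma(0)}$. For $0\le s\le b$, the map $1+sC$ is invertible and
\[
R_{\sigma(s)}\big((1+sC)x,(1+sC)y\big)=R_{\sigma(0)}(x,y)\qquad(x,y\in\cN^\perp).
\]
In particular, $\im\cR$ is parallel along $\sigma$, including at $\sigma(b)$. If $\sigma$ extends to a complete geodesic in the leaf, then $C$ has no nonzero real eigenvalue.
\end{lem}

\begin{proof}
For $v,J_1,J_2$ as above, the second Bianchi identity gives $\n_v(R(J_1,J_2))=0$. This proves the formula for $s<b$, and for $s=b$ by continuity. A vector killed by $1+sC$ would be null at $\sigma(0)$.
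\end{proof}

\begin{lem}\label{eigen}
Let $u$ be a unit null field on an open subset of $W\setminus W_B$, and let $C=C_u$. At points of $W_2$, the map $C$ preserves $E$, and $C|_E$ is diagonalizable over $\R$. On $W_A$ we have $\n u=0$.
\end{lem}

\begin{proof}
Differentiating $R(\cdot,\cdot)u=0$ gives $\sum_{\mathrm{cyc}}R(x,y)Cz=0$. Identify $\Lambda^2u^\perp$ with $u^\perp$ by the cross product, so that $\cR$ becomes a symmetric matrix $G\ge0$. The identity then reads $\sum_iGe_i\times Ce_i=0$, that is, $CG=GC^{t}$. Hence $C$ preserves $\im G$ and is diagonalizable over $\R$ there. On $W_2$ we have $\im G=E$, and on $W_A$ we have $\im G=u^\perp$. By Lemma \ref{null}, null geodesics never leave the open set $W_A$, so $C=0$ there.
\end{proof}

\subsubsection{Pieces and parallel sets}
Cut $M$ along finitely many disjoint closed flat totally geodesic hypersurfaces, and let $N$ be one of the resulting compact \emph{pieces}. Its universal cover $\tN$ is a closed convex subset of $X$ bounded by flat hyperplanes, which we call \emph{walls}. Write $\Gamma_N=\pi_1(N)$.

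\begin{thm}[Leeb--Scott \cite{LeSc}]\label{LS}
If $M$ is not flat, it can be cut in this way so that each piece $N$ is either \emph{Seifert fibered}, in which case $\Gamma_N$ has a normal subgroup $\Z^2$, or \emph{atoroidal}, meaning that every subgroup $\Z^3$ of $\Gamma_N$ preserves a wall.
\end{thm}

The curvature vanishes at a point of a wall where some null vector is transverse to the wall. So, by Lemma \ref{null}, the leaves of $\cN$ through nonflat points of $\Int\tN$ never reach a wall.

Two flats are \emph{parallel} if they are at finite Hausdorff distance. The \emph{parallel set} of a $k$-flat in $\tN$ is the union of the flats in $\tN$ parallel to it. It is a closed convex set $P=\R^k\times Y$, and $\Gamma_P$ denotes its stabilizer in $\Gamma_N$. We call a convex set \emph{thick} if it has interior points in $X$. If $P$ is thick, the factor $\R^k$ is null at every point of $P$.

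For $\gamma\in\Gamma_N\setminus\{1\}$, let $\Min(\gamma)\subset\tN$ be the union of its axes, and let $Z(\gamma)\subset\Gamma_N$ be its centralizer. If $\Min(\gamma)$ is thick, it is the whole parallel set of an axis, because an isometry of $Y$ fixing an open set is trivial. We use the following standard facts.
\begin{itemize}
\item[(F1)] Solvable subgroups of $\Gamma_N$ are virtually abelian. An abelian subgroup $A$ is free of finite rank and acts cocompactly by translations on a flat, which may be chosen in any nonempty closed convex $A$-invariant set. The centralizer of $A$ has finite index in its normalizer \cite[II.7]{BH}.
\item[(F2)] The centralizer of $A$ acts cocompactly on $\bigcap_{a\in A\setminus\{1\}}\Min(a)$; see \cite{Rua}. If $\Min(\gamma)=\R\times Y$, then $Z(\gamma)$ has a finite index subgroup $\la\gamma\ra\times\Lambda$, with $\Lambda$ acting freely, properly and cocompactly on $Y$ \cite[II.6.10, II.6.12]{BH}.
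\item[(F3)] If $X$ has a Euclidean de Rham factor, then $\pi_1(M)$ has a nontrivial normal abelian subgroup \cite{Ebe}.
\item[(F4)] The unit field $\xi$ pointing to a given point at infinity is $C^1$. If $K(\xi,\cdot)\ge-k^2$ along the flow line issuing from $y$, then $|\n\xi|\le k$ at $y$; see \cite{HI}.
\end{itemize}

\subsection{Degeneracy of the Ricci tensor}

\begin{prop}\label{noB}
The set $W_B$ is empty.
\end{prop}

\begin{proof}
On $W_2\cup W_B$ we can write $\cR(\nu\wedge x)=\nu\wedge Qx$, with $Q\ge0$ on $\nu^\perp$ of rank at least two. Then $-\Ric=Q\oplus\tr Q$, so $\nu$ spans the eigenspace of the largest eigenvalue of $-\Ric$. Hence $\nu$ extends smoothly, up to sign, as this eigenvector to a neighborhood $W'\subset W$ of $W_2\cup W_B$. On $W'$ put $Q=-\Ric|_{\nu^\perp}$, let $T$ be its cofactor matrix, and set
\[
w=-\n_\nu\nu,\qquad V_\epsilon=\frac{Tw}{\epsilon+|w|^2}\quad(\epsilon>0).
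\]
At points of $W'\setminus W_B$, the tensor $T$ is a positive multiple of $u\otimes u$, where $u$ spans $\cN$. Wherever $u$ is a smooth field, $\la w,u\ra=\la\n_\nu u,\nu\ra$. So $V_\epsilon=0$ on $W'\cap W_A$, by Lemma \ref{eigen}, and $V_\epsilon$ extends by zero to a smooth field on $W$. Since $\tr T=\tau$ on $W_2\cup W_B$, we have $|V_\epsilon|\le\tau/\sqrt\epsilon$.

Consider the open set $O=W_B\cup\{Tw\ne0\}\subset W_2\cup W_B$. We claim that
\begin{equation}\label{tg}
\n_x\nu=0\quad\text{on $O$, for all }x\perp\nu .
\end{equation}
On $W_B$ this is due to \cite{CRW}; here is a short proof. The second Bianchi identity on $(\nu,x,y)$, projected to $\Lambda^2\nu^\perp$, gives $\n_x\nu\wedge Qy=\n_y\nu\wedge Qx$. In an eigenbasis $e_i$ of $Q$ with eigenvalues $q_i>0$, this says that $\n_{e_i}\nu=a_ie_i$ with $a_i/q_i+a_j/q_j=0$ for all $i\ne j$. So all $a_i$ vanish. By continuity, $\n\nu$ vanishes on $\nu^\perp$ throughout $\overline{W_B}\cap W$.

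Now take a point of $O\setminus\overline{W_B}$. There $c=\la C_u\nu,\nu\ra$ is nonzero, and it is an eigenvalue of $C_u$ because $C_uE\subset E$. By Lemma \ref{null}, the null geodesic through the point must leave $W\setminus\overline{W_B}$, and it does so at a point of $W_2\cap\overline{W_B}$. Until then it stays in $O$, since the eigenvalue becomes $c/(1+sc)$. The same lemma gives $\n_u\nu=0$ on $O\setminus\overline{W_B}$, with $E$ parallel along $u$. By \eqref{transport}, $\n_{(1+sC_u)x}\nu$ is independent of $s$. For $x\in E$ it vanishes at the exit point. This proves \eqref{tg}.

Thus $\nu^\perp$ has flat totally geodesic leaves in $O$. Computing $R(x,\nu)\nu$ from \eqref{tg} gives
\[
\n_xw=Qx-\la x,w\ra w\qquad(x\perp\nu).
\]
So, locally on a leaf $H$, we have $w=\n\log f$ with $\Hess f=fQ$. The cofactor matrix $f^2T$ of a Euclidean Hessian is divergence free, whence $\dv_HT=-2Tw$. Also $\dv V=\dv_HV+\la V,w\ra$ for any field $V\perp\nu$. It follows that
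\[
\dv(Tw)=3\det Q-2T(w,w),\qquad \la Tw,\n|w|^2\ra=2|w|^2\big(\det Q-T(w,w)\big).
\]
Therefore, on $O$,
\begin{equation}\label{divid}
\dv V_\epsilon=\frac{(3\epsilon+|w|^2)\det Q-2\epsilon\,T(w,w)}{(\epsilon+|w|^2)^2}.
\end{equation}
On $W\setminus O$ the field $V_\epsilon$ vanishes, so its divergence vanishes almost everywhere there.

Let $\eta\colon\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Then
\[
\Big|\int_M\eta(\tau/\delta)\dv V_\epsilon\Big|\le \mathrm{const}\cdot\epsilon^{-1/2}\vol\{0<\tau<\delta\}\longrightarrow0\qquad(\delta\to0).
\]
Together with \eqref{divid}, this yields
\[
\int_{W_B}\frac{\det Q}{\epsilon+|w|^2}\le\int_O\frac{2\epsilon\,\tau|w|^2}{(\epsilon+|w|^2)^2}.
\]
The integrand on the right is at most $\tau/2$ and tends to zero pointwise as $\epsilon\to0$. The left side increases as $\epsilon$ decreases, and $\det Q>0$ on $W_B$. Hence $W_B=\emptyset$.
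\end{proof}

\subsection{Local splitting}

The arguments of this subsection are adapted from the proof of \cite[Theorem A]{FZ}.

\begin{lem}\label{shear}
Let $u$ be a unit null field on an open subset of $X$. Assume that its flow lines are complete geodesics, along each of which $\n^2u$ is bounded. If $\n_xu=a\la x,\nu\ra e$ for all $x$, with $a>0$ and $\nu,e$ orthonormal, then $K(e,\nu)=0$.
\end{lem}

\begin{proof}
Since $(\n u)^2=0$, the tensor $\n u$ is parallel along the flow, and so are $a$, $\nu$ and $e$. Apply \eqref{transport} to $a$ and $\nu$, with $J=e$ and $J=\nu+sae$. As $\n a$ and $\n\nu$ are bounded along each flow line, we obtain $e(a)=0$ and $\n_e\nu=0$.

For a field $x\perp\nu$ we have
\[
0=R(x,\nu)u=\n_x(ae)-a\la[x,\nu],\nu\ra e .
\]
Hence $\n_xe=0$ for all $x\perp\nu$. Taking $x=e$ also gives $[e,\nu]\perp\nu$, that is, $\la\n_\nu e,\nu\ra=0$. Consequently
\[
\la R(e,\nu)e,\nu\ra=\la\n_e\n_\nu e,\nu\ra=e\la\n_\nu e,\nu\ra-\la\n_\nu e,\n_e\nu\ra=0.\qedhere
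\]
\end{proof}

\begin{prop}\label{split}
\leavevmode
\begin{itemize}
\item[(a)] On $W$, the line field $\cN$ is parallel and has complete leaves.
\item[(b)] Let $N$ be a piece whose interior does not meet $W$. On the set of nonflat points of $\Int N$, the plane field $\cN$ is parallel and has complete leaves.
\end{itemize}
In both cases, nearby leaves in $X$ are parallel flats.
\end{prop}

\begin{proof}
Completeness follows from Lemma \ref{null} and Proposition \ref{noB}. Thus no splitting tensor has a nonzero real eigenvalue.

(a) By Lemma \ref{eigen}, the open set where $\n u\ne0$ lies in $W_2$. On it, $C_u|_E=0$ and $C_u\nu=ae$ with $a>0$ and $e\in E$. Since $\cR$ vanishes on $\Lambda^2E$, Lemma \ref{null} shows that $\cR$ is parallel along the flow. So each flow line stays over a level set of $\tau$, which is a compact subset of $W\subset M$, and $\n^2u$ is bounded along it. Now Lemma \ref{shear} contradicts $K(e,\nu)<0$.

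(b) Put $\kappa=\tr\cR$. By Lemma \ref{null}, $\kappa(s)\det(1+sC_v)=\kappa(0)$ along the geodesic with initial vector $v\in\cN$. So the geodesic flow on the unit circle bundle of $\cN$ preserves the finite measure $\kappa\,d\vol\,d\theta$. If $\det C_v\ne0$, then $\kappa(s)\to0$. By Poincar\'e recurrence this cannot happen on an open set. Hence all $C_v$ are nilpotent, and at each point they span a space of dimension at most one.

On the open set where this space is nonzero, let $u\in\cN$ be a unit vector orthogonal to the kernel of $v\mapsto C_v$. For null fields $v,v'$ parallel along a leaf, the Riccati equation reads $\n_{v'}C_v=-C_vC_{v'}=0$. So $\kappa$, $C$ and $u$ are parallel along the leaves. By compactness of $N$, all derivatives of $u$ are bounded along each leaf. Since $\n u$ is nilpotent and $\n u(1+s\n u)^{-1}$ is bounded, we get $(\n u)^2=0$. Therefore $\n u$ vanishes on $\cN\oplus\im C_u$. It thus has the form in Lemma \ref{shear}, with $K(e,\nu)<0$, which is a contradiction.
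\end{proof}

\subsection{The boundary of a parallel set}

Fix a piece $N$. The following proposition is what allows us to ignore the irregularity of $\partial W$.

\begin{prop}\label{flux}
Let $P\subset\tN$ be a thick parallel set of a line. At almost every point of $\partial P$, the unit normal $n$ satisfies $\cG n=0$. In particular, the planes tangent to $\partial P$ at such a point have zero curvature.
\end{prop}

\begin{proof}
A convex hypersurface is twice differentiable almost everywhere. So almost every $z\in\partial P$ lies on the boundary of a ball contained in $P$. It then lies on the boundary of a tube $\{\rho\le r\}\subset P$, where $\rho$ is the distance to one of the lines of $P$. Let $\ell$ be the line of $P$ through $z$.

The assertion is clear if $z$ lies on a wall or is a flat point. Otherwise $z\notin W$, by Proposition \ref{split}(a), so $z$ has rank one. We must show that $\cN_z$ is tangent to the tube. Assuming that it is not, we will prove that $z\in\Int P$.

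Let $\xi$ be the unit field pointing to an endpoint of $\ell$. It is null on $P$. Let $D$ be the plane belonging to the two smallest eigenvalues of $-\Ric$, and let $\Pi$ be the projection onto $D$. Both $\cR$ and $\n\rho$ are parallel along $\ell$, and $M$ is compact. Hence, on a neighborhood of $\ell$ of fixed radius, $\cR\ne0$, the tensor $\Pi$ is smooth with bounded derivative, and $|\Pi\n\rho|\ge c$ for some $c\in(0,1]$. Moreover $\cN\subset D$, and away from $\partial W$ we have
\begin{equation}\label{DN}
(\n_x\Pi)v=0\qquad(x\in D,\ v\in\cN).
\end{equation}
Indeed, $\cN$ is parallel on $W$, while outside $\overline W$ the field $D=\cN$ has totally geodesic leaves.

Put $h=\max(\rho-r,0)$ and $d=d(\cdot,\ell)$. For small $\delta>0$, define
\[
U=\{d+4h/c<\delta\},\qquad \theta=\mathrm{dist}(\xi,\cN),\qquad \mu=\sup_{U\setminus\partial W}\theta .
\]
The set $U$ is a convex neighborhood of $\ell$, and $\theta=0$ where $h=0$. Below, $\lesssim$ means inequality up to a constant independent of $\delta$. The estimates $|K(\xi,\cdot)|\lesssim\mu^2$ and $|(\n_x\Pi)\xi|\lesssim\mu|x|$, for $x\in D$, hold on the dense set $U\setminus\partial W$, and hence on $U$.

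Forward flow lines of $\xi$ stay in $U$, by convexity. So (F4) gives
\begin{equation}\label{e1}
|\n\xi|\lesssim\mu\quad\text{on }U.
\end{equation}
The shortest geodesics from a point of $U$ to $\ell$ and to the tube also stay in $U$. Integrating \eqref{e1} along them gives
\begin{equation}\label{e2}
|\la\xi,\n d\ra|+|\la\xi,\n\rho\ra|\lesssim\mu\delta\quad\text{on }U\setminus\ell .
\end{equation}
Next, follow the unit field $-\Pi\n\rho/|\Pi\n\rho|$ from a point with $h>0$. The function $h$ decreases at rate at least $c$, so the curve stays in $U$ and reaches $\{h=0\}$ in time less than $\delta$. Along it, the derivative of $\xi-\Pi\xi$ is $\lesssim\mu$. Hence
\begin{equation}\label{e3}
|\xi-\Pi\xi|\lesssim\mu\delta\quad\text{on }U.
\end{equation}
In particular, $\theta\lesssim\mu\delta$ on $U\setminus\overline W$.

It remains to estimate $\theta=|u\wedge\xi|$ on $U\cap W\cap\{h>0\}$, where $u$ spans $\cN$. By \eqref{e2} and \eqref{e3}, the vector $\xi$ is within distance $\lesssim\mu\delta$ of the line $D\cap(\n\rho)^\perp$. Since $u\in D$ and $\n_\xi\xi=0$, there is a constant $c_1$ such that, along a null geodesic in this set,
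\[
|\dot h|\ge c\,\theta-c_1\mu\delta,\qquad|\dot d|\le\theta+c_1\mu\delta,\qquad|\dot\theta|\le c_1\mu\,\theta .
\]
Put $c_2=2c_1/c$. As long as $\theta\ge c_2\mu\delta$, we get
\[
|\dot h|\ge c\,\theta/2,\qquad |\dot d|\le2\theta,\qquad|\dot\theta|\le c_2\mu|\dot h| .
\]
Suppose that $\mu>0$ and that $\theta>2c_2\mu\delta$ at some point. Follow the null geodesic through it in the direction in which $h$ decreases. Then $d+4h/c$ does not increase, so the geodesic stays in $U$, and $\theta$ changes by less than $c_2\mu\delta$. The geodesic therefore reaches $\{h=0\}$ with $\theta>0$, which is impossible.

We have shown that $\mu\lesssim\mu\delta$, so $\mu=0$ for small $\delta$. By \eqref{e2}, the functions $d$ and $h$ are now constant along the flow lines of $\xi$ in $U$. These are thus complete lines parallel to $\ell$, and $z\in\Int P$.
\end{proof}

We draw two consequences.

\begin{lem}\label{convex}
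Let $P\subset\tN$ be a thick parallel set of a line. Let $f$ be a smooth Lipschitz convex function on $X$, invariant under a finite index subgroup $G$ of $\Gamma_P$. Then $df=0$ on $W\cap\Int P$.
\end{lem}

\begin{proof}
Let $P^*=P\setminus\bigcup_{\gamma\in\Gamma_N\setminus\Gamma_P}\gamma P$. This set contains $W\cap P$, because $\dim\cN=1$ on $W$. The quotient $P^*/\Gamma_P$ injects into $N$, so $P^*/G$ has finite volume.

If $P'$ is a finite intersection of translates of $P$, then either $P'$ has measure zero or Proposition \ref{flux} applies almost everywhere on $\partial P'$. In both cases $1_{P'}\cG$ is divergence free as a distribution. By inclusion--exclusion and dominated convergence, so is $1_{P^*}\cG$.

Put $\psi=f+\sqrt{1+f^2}$, which is again Lipschitz and convex. Test $1_{P^*}\cG$ against $\eta_j\n\psi$, where the $\eta_j$ are cutoff functions on $X/G$ increasing to $1$, with $\n\eta_j\to0$ uniformly. This gives $\int_{P^*/G}\la\cG,\Hess\psi\ra=0$. Hence
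\[
\cG(\n f,\n f)=0\quad\text{and}\quad\la\cG,\Hess f\ra=0\qquad\text{on }W\cap\Int P .
\]
On the open subset where $df\ne0$, the first equation shows that we are in $W_2$ and that $\n f/|\n f|=\pm\nu$. The second shows that $\Hess f$ is a multiple of $\nu\otimes\nu$. Then $\nu$ is parallel, and hence null, which is absurd.
\end{proof}

\begin{prop}\label{dich}
Suppose that $N$ is atoroidal and that $\Min(\gamma)$ is thick for some $\gamma\in\Gamma_N\setminus\{1\}$. Then $Z(\gamma)$ is virtually abelian or has finite index in $\Gamma_N$.
\end{prop}

\begin{proof}
Write $P=\Min(\gamma)=\R\times Y$ and take $\Lambda$ as in (F2), preserving orientation. Then $Y/\Lambda$ is a compact $3$-manifold with locally convex boundary.

We first show that every boundary component $\Sigma$ has $\chi(\Sigma)\ge0$. The metric of $Y$ is locally the restriction of a smooth metric, since $Y$ lies in the smooth hypersurface $\exp_y(T_yY)$ for $y\in\Int Y$. So we may extend the metric of $Y/\Lambda$ to a slightly larger open manifold. The outer parallel surfaces $\Sigma_\epsilon$ are then $C^{1,1}$. Their principal curvatures are at least $-O(\epsilon)$, and their total mean curvature is bounded. Applying the Gauss equation and the Gauss--Bonnet theorem to $\Sigma_\epsilon$, and letting $\epsilon\to0$, we find
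\[
2\pi\chi(\Sigma)\ge\int_\Sigma K(T\Sigma)=0,
\]
where the last equality is Proposition \ref{flux}.

The interior of $Y$ is homeomorphic to $\R^3$, so $Y/\Lambda$ is irreducible. If some $\Sigma$ is a sphere or a compressible torus, then $Y/\Lambda$ is a ball or a solid torus, and $Z(\gamma)$ is virtually abelian. Otherwise, each component $\Xi$ of $\partial P$ is preserved cocompactly by a subgroup $\Z^3$. As $N$ is atoroidal, $\Xi$ is at finite Hausdorff distance from a wall $H$.

Let $O_\Xi$ be the open set of points of $X\setminus P$ whose nearest point in $P$ lies in $\Xi$. Its boundary is contained in $\Xi$. Let $X_r$ be the set of points on the same side of $H$ as $\tN$ and at distance more than $r$ from $H$. This set is connected, and it misses $\Xi$ for large $r$. So either $X_r\subset O_\Xi$ or $X_r\cap O_\Xi=\emptyset$.

In the first case $P$ lies within distance $r$ of $H$, and $Z(\gamma)$ is virtually $\Z^3$. In the second case $O_\Xi\cap\tN$ lies within bounded distance of $H$, and hence of $P$. There are finitely many $Z(\gamma)$-orbits of components $\Xi$. So if the second case occurs for all of them, $\tN$ lies within bounded distance of $P$. Then $Z(\gamma)$ acts cocompactly on $\tN$ and has finite index.
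\end{proof}

\subsection{Atoroidal pieces}

Let $P=\R^k\times Y\subset\tN$ be a parallel set, and suppose that $\cN=\R^k$ at some interior point $(0,p)$. Then $\Gamma_P$ preserves the splitting. Let $L$ be the closure of its image in the Lie group $\Isom(Y)$. Let $L^0$ be the identity component of $L$, and let $\Gamma_P^0\subset\Gamma_P$ be the preimage of $L^0$.

\begin{lem}\label{rec}
The group $\Gamma_P^0$ acts cocompactly on $\R^k\times L^0p$.
\end{lem}

\begin{proof}
We have $\cN=\R^k$ on a uniform neighborhood of $\R^k\times L^0p$. An element of $\Gamma_N$ that takes one point of this neighborhood to another preserves $P$. Consider the orbit of an orthonormal frame at $(0,p)$ under $\R^k\times L^0$. If two frames of this orbit have sufficiently close images in $N$, then some element of $\Gamma_P$ takes the first close to the second. The image of this element in $L$ lies in $L^0$, since $L^0$ is open. The lemma now follows from the compactness of the frame bundle of $N$.
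\end{proof}

\begin{prop}\label{center}
Suppose that $X$ has no Euclidean factor and that $N$ is atoroidal. Then some nontrivial element of $\Gamma_N$ has a centralizer of finite index.
\end{prop}

\begin{proof}
Assume the contrary. Then $\Gamma_N$ is not virtually abelian, so $N$ is not flat. By Proposition \ref{dich},
\begin{equation}\label{va}
Z(\gamma)\text{ is virtually abelian whenever }\Min(\gamma)\text{ is thick.}
\end{equation}

\medskip
\noindent\textbf{Case 1: $W$ meets $\Int\tN$.}
Let $P=\R\times Y$ be the parallel set of the null line through a point of $W\cap\Int\tN$. By Proposition \ref{split}, this point is interior to $P$. Let $G\subset\Gamma_P$ be the subgroup of index at most two that acts on $\R$ by translations. Put $A=G\cap\Gamma_P^0$. This group is normal in $\Gamma_P$, and it is infinite by Lemma \ref{rec}.

The image of $A$ is dense in the connected group $L^0$. So $A$ is generated by the elements whose images lie in any prescribed neighborhood of the identity. The commutator of two such elements acts trivially on $\R$ and moves $p$ very little. It is therefore trivial, because $M$ has positive injectivity radius. Thus $A$ is abelian.

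Take $a\in A\setminus\{1\}$. By (F1), the smooth Lipschitz convex function $y\mapsto d(y,ay)$ is invariant under a finite index subgroup of $\Gamma_P$. Lemma \ref{convex} gives $W\cap\Int P\subset\Min(a)$. So $\Min(a)$ is thick and its axes are null, whence $\Min(a)=P$ and $G\subset Z(a)$.

By \eqref{va}, a finite index subgroup of $\Gamma_P$ is abelian. It preserves a flat $F$, and $\dim F\le3$. Lemma \ref{convex}, applied to $\sqrt{1+d(\cdot,F)^2}$, now puts the open set $W\cap\Int P$ inside $F$. This is a contradiction.

\medskip
\noindent\textbf{Case 2: $W$ does not meet $\Int\tN$.}
By Proposition \ref{split}(b), each nonflat point of $\Int\tN$ lies on a unique flat plane tangent to $\cN$. We call these planes \emph{sheets}. The parallel set $P_S=\R^2\times Y_S$ of a sheet $S$ contains a neighborhood of $S$. It is disjoint from every sheet that is not parallel to $S$. Our aim is to find two nonparallel sheets with a common direction, and then to contradict \eqref{va}.

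\smallskip
\emph{Step 1. The group $\Gamma_{P_S}$ is virtually abelian and acts cocompactly on $P_S$.}

The set $P_S$ does not contain arbitrarily large balls of $X$, since otherwise a limit of its translates would give $X$ a Euclidean factor. In particular $\partial Y_S\ne\emptyset$. So $L^0$ has no open orbit in the surface $Y_S$, and $\dim L^0\le1$.

Suppose that $\dim L^0=1$. Then $Y_S/L^0$ is an interval, and $\partial Y_S$ consists of at most two orbits. The interval is bounded, because $Y_S$ does not contain arbitrarily large discs. By Lemma \ref{rec}, the group $\Gamma^0_{P_S}\subset\Isom(\R^2)\times L^0$ acts cocompactly on $P_S$. It is solvable, and hence virtually abelian.

Suppose that $L^0$ is trivial. Then $\Gamma^0_{P_S}$ acts trivially on $Y_S$ and cocompactly on $\R^2$. By Bieberbach's theorem it contains a lattice $A$ of translations. The common minimal set of $A$ is $P_S$. So the centralizer of $A$ acts cocompactly on $P_S$ by (F2), and it is virtually abelian by \eqref{va}. This completes Step 1.

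Choose an abelian subgroup $A_S$ of finite index in $\Gamma_{P_S}$, and a flat $F_S\subset P_S$ on which it acts cocompactly by translations. Then $P_S$ lies within bounded distance of $F_S$. Either $F_S$ is a plane parallel to $S$, or $\dim F_S=3$. In the latter case we take $F_S$ to be a wall, which is possible because $N$ is atoroidal.

\smallskip
\emph{Step 2. Let $S$ be a sheet at constant distance $t$ from a wall $H$. Then every line in $\tN$ at constant distance at least $t$ from $H$ is parallel to a line in $S$. In particular, two sheets within bounded distance of the same wall are parallel.}

Otherwise the projections to $H$ of the line and of $S$ meet transversally. The normal geodesic from their intersection point lies in the flat strip between the line and its projection. It also lies in the flat slab between $S$ and its projection, and it meets $S$ at time $t$. At that point, the tangent plane of the strip is complementary to $\cN=TS$, so it has negative curvature. This is impossible for a flat strip.

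\smallskip
\emph{Step 3. Let $B\subset\tN$ be a thick closed convex set containing a plane parallel to $S$. If every sheet that meets $\Int B$ is parallel to $S$, then $B\subset P_S$.}

For $\zeta\in\partial_\infty S$, let $\xi_\zeta$ be the unit field pointing to $\zeta$. At a nonflat point of $\Int B$ it is tangent to the sheet, so it is null throughout $B$. Its forward flow preserves $B$, so it is parallel on $B$ by (F4). The field $\xi_\zeta+\xi_{-\zeta}$ vanishes on the given plane, and hence on $B$. Thus the $\xi_\zeta$ are complete parallel fields on $B$, and their orbits are planes parallel to $S$.

\smallskip
\emph{Step 4. There are two nonparallel sheets that contain parallel lines.}

Fix a sheet $S$ and write $F=F_S$. Not all sheets are parallel to $S$, for otherwise $\Gamma_N=\Gamma_{P_S}$ would be virtually abelian. Let $\mathcal C$ be the closure of the union of those that are not. It is $A_S$-invariant, so it contains a point $z$ nearest to $F$. Then $z\in P_S$: either $z\in F$, or Step 3 applies to the set of points of $\tN$ within distance $d(z,F)$ of $F$.

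Choose sheets $S_j$, not parallel to $S$, that converge to a flat plane $F'$ through $z$. The plane $F'$ misses $\Int P_S$. So $T_zF'$ lies in a supporting hyperplane of $P_S$ at $z$, which also contains the factor $\R^2$. Two planes in a $3$-dimensional space share a line. Hence $F'$ contains a complete line lying in $P_S$.

Fix $r>\sup_{P_S}d(\cdot,F)$, and consider the convex sets
\[
B_j=\{y\in S_j:d(y,F)\le r\}\subset S_j\cong\R^2 .
\]
For large $j$ they have interior points, and they contain segments whose lengths tend to infinity. Also $B_j\ne S_j$. This is clear if $\dim F=2$, and follows from Step 2 if $F$ is a wall. So $\partial B_j$ contains a convex curve whose length tends to infinity and whose total turning is at most $2\pi$. It therefore contains arcs with length tending to infinity and turning tending to zero.

Move the midpoints of these arcs into a compact set by elements of $A_S$, and pass to a limit. We obtain a line $\ell\subset\tN$ at constant distance $r$ from $F$. It is parallel to a line in $S$, again by Step 2 if $F$ is a wall. The parallel set $P$ of $\ell$ contains $P_S$, and it is strictly larger because $\ell\not\subset P_S$. By Step 3, $\Int P$ meets a sheet $S'$ that is not parallel to $S$. The lines of $P$ are null, so one of them lies in $S'$.

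\smallskip
\emph{Step 5. Conclusion.}

Let $S$, $S'$ and $P=\R\times Y$ be as in Step 4. The group $A_S$ fixes $\partial_\infty F_S$ pointwise, so it preserves $P$ and acts on $\R$ by translations. It acts cocompactly on $F_S$, which contains a line of $P$. Hence infinitely many of its elements move a given point of $Y$ by a bounded amount. Taking quotients of such elements, we find $a_j\in A_S\setminus\{1\}$ whose actions on $Y$ converge to the identity.

The sheets $a_jS'$ converge to $S'$, so they are parallel to $S'$ for large $j$. Thus $a_j\in\Gamma_{P_{S'}}$, and a power $a\ne1$ of $a_j$ lies in $A_S\cap A_{S'}$. We have $F_S\cup F_{S'}\subset\Min(a)$, and we claim that $\Min(a^2)$ is thick.

If one of the two flats is a wall, then by Step 2 it does not contain the other. So the convex set $\Min(a)$ is already thick. If both are planes, the axes of $a$ have the direction common to $S$ and $S'$, which is the direction of $P$. Then $a$ fixes two distinct lines of $Y$ pointwise, so its fixed set in $Y$ has dimension at least two. Hence $a^2$ acts trivially on $Y$, and $\Min(a^2)=P$.

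By \eqref{va}, the group generated by $A_S$ and $A_{S'}$ is virtually abelian. So $S$ and $S'$ lie within bounded distance of a single flat, on which an abelian subgroup of $\Gamma_N$ acts cocompactly. This flat has dimension three, because the two sheets are not parallel and $X$ is not flat. As $N$ is atoroidal, it is parallel to a wall. This contradicts Step 2.
\end{proof}

\subsection{Proof of the main theorem}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
A parallel field is null, so (iii) implies (ii). The Gauss--Bonnet integrand vanishes wherever there is a nonzero null vector, so (ii) implies (i).

Assume (i). If $X$ has a Euclidean factor, take $M$ as the only piece. Otherwise, cut $M$ as in Theorem \ref{LS}. For each piece $N$ there is an element $\gamma\in\Gamma_N\setminus\{1\}$ whose centralizer has finite index. This follows from (F3) and (F1) in the Euclidean factor case, from (F1) for a Seifert fibered piece, and from Proposition \ref{center} for an atoroidal piece.

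The displacement function of $\gamma$ is bounded on $\tN$, so $\gamma$ takes each wall to a parallel wall. At most two walls are parallel to each other. After replacing $\gamma$ by $\gamma^2$, it therefore preserves every wall and acts on it by a translation. Its displacement function is now bounded and convex on $\tN$, and is minimal at every point of $\partial\tN$. By restricting to maximal geodesics in $\tN$, we see that it is constant. Thus $\tN=\Min(\gamma)=\R\times Y$.

Take $\Lambda$ as in (F2). It acts by $\lambda(s,y)=(s+t(\lambda),\lambda y)$ for a homomorphism $t\colon\Lambda\to\R$. A partition of unity gives a smooth function $\phi$ on $Y$ with $\phi(\lambda y)=\phi(y)+t(\lambda)$. The map $(s,y)\mapsto(s-\phi(y),y)$ then identifies the finite cover $\tN/(\la\gamma\ra\times\Lambda)$ of $N$ with $S^1\times(Y/\Lambda)$. The circles are the orbits of the parallel field $\partial_s$. This proves (iii).

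Finally, assume (iii). Passing to a double cover, we may suppose that $M$ is oriented. Replace each one-sided hypersurface by the boundary of a thin tubular neighborhood; this adds a piece finitely covered by $T^3\times[0,1]$. Every piece $N$ is now finitely covered by a product with a circle. Such a product has a self-map of degree two preserving its boundary, so the relative simplicial volume $\|N,\partial N\|$ vanishes. Simplicial volume is subadditive under gluing along boundary components with amenable fundamental groups \cite{Gro82}, \cite[Theorem 3]{BBFIPP}. Hence
\[
\|M\|\le\sum_N\|N,\partial N\|=0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Bro} T. G. Brooks, \emph{Non-negative curvature and conullity of the curvature tensor}, arXiv:1903.07582.

\bibitem{BBFIPP} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini and M. B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. 6 (2014), 1--25.

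\bibitem{BFR} M. Bucher, S. Francaviglia and G. Rago, \emph{Angle cocycles, Euler characteristic, and simplicial volume of smooth manifolds}, arXiv:2610.32342.

\bibitem{BK07} M. Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $\mathrm{SL}_3\R/\mathrm{SO}(3)$}, Geom. Dedicata 125 (2007), 203--224.

\bibitem{Che} S.-S. Chern, \emph{On curvature and characteristic classes of a Riemann manifold}, Abh. Math. Sem. Univ. Hamburg 20 (1955), 117--126.

\bibitem{CRW} C. Connell, Y. Ruan and S. Wang, \emph{Nonpositively curved $4$-manifolds with zero Euler characteristic}, arXiv:2309.15766.

\bibitem{CW20} C. Connell and S. Wang, \emph{Some remarks on the simplicial volume of nonpositively curved manifolds}, Math. Ann. 377 (2020), 969--987.

\bibitem{Ebe} P. Eberlein, \emph{Euclidean de Rham factor of a lattice of nonpositive curvature}, J. Differential Geom. 18 (1983), 209--220.

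\bibitem{FZ} L. A. Florit and W. Ziller, \emph{Manifolds with conullity at most two as graph manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020); arXiv:1611.06572.

\bibitem{Gro82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. 56 (1982), 5--99.

\bibitem{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{HI} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. 12 (1977), 481--491.

\bibitem{KW} I. Kim and X. Wan, \emph{Positivity of simplicial volume for closed nonpositively curved four-manifolds with nonzero Euler characteristic}, arXiv:2506.09524.

\bibitem{LS06} J.-F. Lafont and B. Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. 197 (2006), 129--143.

\bibitem{LeSc} B. Leeb and P. Scott, \emph{A geometric characteristic splitting in all dimensions}, Comment. Math. Helv. 75 (2000), 201--215.

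\bibitem{Mal} R. Maltz, \emph{The nullity spaces of curvature-like tensors}, J. Differential Geom. 7 (1972), 519--523.

\bibitem{Rua} K. Ruane, \emph{Dynamics of the action of a $\mathrm{CAT}(0)$ group on the boundary}, Geom. Dedicata 84 (2001), 81--99.

\bibitem{Sch} V. Schroeder, \emph{Structure of flat subspaces in low dimensional manifolds of nonpositive curvature}, Manuscripta Math. 64 (1989), 77--105.

\end{thebibliography}

\end{document}
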